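\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{df}[thm]{Definition}
\newtheorem{rk}[thm]{Remark}
\newtheorem*{m0}{Theorem M0}
\newtheorem*{m1}{Theorem M1}
\newtheorem*{m2}{Theorem M2}
\newtheorem*{m3}{Theorem M3}
\newtheorem*{m4}{Theorem M4}
\newcommand{\g}{\mathbf g}
\newcommand{\M}{\mathcal M}
\newcommand{\R}{\mathbb R}
\newcommand{\FF}{\mathcal F}
\newcommand{\CC}{\mathcal C}
\newcommand{\Lb}{\underline L}
\newcommand{\pr}{\partial}
\newcommand{\les}{\lesssim}
\newcommand{\ep}{\epsilon}
\newcommand{\de}{\delta}
\newcommand{\si}{\sigma}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
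\newcommand{\Om}{\Omega}
\newcommand{\Si}{\Sigma}
\newcommand{\De}{\Delta}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\arsinh}{arsinh}

\title{Global and exterior stability of Minkowski spacetime\\ for $H^{2+\de}$ initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Minkowski spacetime is globally stable for vacuum initial data which are small in a weighted $H^{2+\de}\times H^{1+\de}$ norm, for any $\de>0$. The metric may decay like $r^{-(s-1)/2}$ for any $s>3/2$. Earlier stability theorems without symmetry require at least $H^3\times H^2$. We also prove exterior stability in the same class, with no smallness assumption. The proof uses no optical function and commutes no vectorfield with the equations. It combines one weighted Bel--Robinson estimate with the local theory of Smith and Tataru, applied in boosted boxes.
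\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Einstein vacuum equations and the Cauchy problem}

An initial data set for the Einstein vacuum equations $\mathbf{Ric}(\g)=0$ is a Riemannian $3$--manifold $(\Si,g)$ with a symmetric $2$--tensor $k$ such that
\begin{equation}\label{constraints}
R(g)=|k|^2-(\tr k)^2,\qquad D^jk_{ij}=D_i\tr k .
\end{equation}
It has a unique maximal globally hyperbolic development $(\M,\g)$ \cite{cbg}. The data $(\R^3,e,0)$, with $e$ the Euclidean metric, give Minkowski spacetime $(\R^{1+3},m)$.

All data in this paper are smooth, but our estimates depend only on the following norm. With $\mathcal A=\{1<r<2\}$, let
\begin{equation}\label{norm}
\begin{split}
\|(g,k)\|_{s,\de}:={}&\|g-e\|_{H^{2+\de}(r<2)}+\|k\|_{H^{1+\de}(r<2)}\\
&+\sup_{R\ge1}R^{\frac{s-1}2}\Big(\|(g-e)(R\,\cdot)\|_{H^{2+\de}(\mathcal A)}+\|R\,k(R\,\cdot)\|_{H^{1+\de}(\mathcal A)}\Big).
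\end{split}
\end{equation}
The exponent $s$ is that of \cite{Shen22}. Following \cite{Shen26}, we say that data in $H^{q+1}\times H^q$ have regularity $q$. Thus \eqref{norm} has $q=1+\de$.

\subsection{Previous works on the stability of Minkowski spacetime}

Global stability is due to Christodoulou and Klainerman \cite{CK}, with $(s,q)=(4,3)$. Klainerman and Nicol\`o \cite{KN} treated the exterior of an outgoing cone, and Lindblad and Rodnianski \cite{LR} gave a proof in wave coordinates. Bieri \cite{Bieri} reached $(s,q)=(2,2)$.

Shen proved exterior stability for $s>3$, $q=2$ in \cite{Shen22}, which is the starting point of this paper. He then obtained global stability for $s>1$, $q=2$ \cite{Shen23}, exterior stability under pointwise bounds with $s=1$, $q=3$ \cite{Shen24}, and global stability for $s=1$, $q=2$ \cite{Shen26}. The last paper also shows that stability fails for $s<1$. Every $s>1$ is also covered, with many more derivatives, by Luk, Oh and Warnick \cite{LOW} and by LeFloch and Ma \cite{LM}.

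The optimal decay is therefore known, while the regularity has stayed at $q=2$ since \cite{Bieri}. In \cite{Shen26}, $q=3/2$ is put forward as the expected limit of the method used there. The local theory goes much lower. It holds for $q>1$ by Klainerman and Rodnianski \cite{KR} and Smith and Tataru \cite{ST}, and for $q=1$ by Klainerman, Rodnianski and Szeftel \cite{KRS}. For the spherically symmetric Einstein--scalar field system, Shen and Wan \cite{SW} prove stability at the critical value $q=1/2$.

\subsection{Rough version of the main theorem}

We prove stability for all $q>1$. The precise statements are Theorems \ref{main} and \ref{exterior}.

\begin{thm}[Main theorem, first version]
Let $s>3/2$ and $\de>0$.
\begin{itemize}
\item Vacuum data on $\R^3$ with $\|(g,k)\|_{s,\de}$ small have a causally geodesically complete development.
\item For any vacuum data with an end on which this norm is finite, the outgoing cones of large spheres carry complete null geodesics. Every causal geodesic which stays outside these cones is future complete.
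\end{itemize}
\end{thm}

The proof differs from that of \cite{Shen22} in four ways.
\begin{enumerate}
\item We use no null foliation. Instead we cover the spacetime by boosted boxes of length $t+r$, whose thickness near the light cone is slightly less than $(t+r)^{1/2}$. After a boost and a dilation, each box is a unit-size problem to which \cite{ST} applies.
\item The only long-time curvature estimate is at the level of $L^2$. It shows that the $H^2$ norm in a box decays exponentially with the number of boxes in time which precede it.
\item The $H^{2+\de}$ norm may grow by a fixed factor from one box to the next. By interpolation, the $H^{2+\de'}$ norm still decays for some $\de'>0$.
\item The local charts are aligned by Poincar\'e transformations transported along rays from the origin. This replaces the estimates for the Ricci coefficients.
\end{enumerate}
Several ingredients have well known sources. The Bel--Robinson method comes from \cite{CK}, and our weight is related to those of Dafermos and Rodnianski \cite{DR} and Alinhac \cite{Alinhac}. The boxes are thickened versions of the unit balls for the edge-b vectorfields used by Hintz \cite{Hintz}. Inside the cone they reflect the Milne geometry, as in \cite{AM}. Lemma \ref{flat} is in the spirit of Uhlenbeck's theorem \cite{Uhl}, and the alignment is a discrete radial gauge. The exterior theorem uses the conic solution operators of Mao and Tao \cite{MT}.

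\begin{rk}
The natural goal is stability for $s\ge1$ and $q\ge1$, and we do not reach it. The endpoint $q=1$ is not covered by \cite{ST}. The restriction $s>3/2$ comes from the boxes. In a box of length $v$ and thickness $\De$, the squared $L^2$ norm of the curvature can be of size $\De^2/v$ for outgoing waves and $v^{2-s}/\De$ for incoming waves, and we need both to decay. We do not claim that $3/2$ is sharp. We also do not recover the smooth double null foliation or the peeling estimates of \cite{Shen22}.
\end{rk}

\subsection{Structure of the paper}
\begin{itemize}
\item Section \ref{prelim} introduces the boxes and the local tools.
\item Section \ref{secmain} states the main theorems and reduces the global one to Theorems M0--M4.
\item Section \ref{secchart} glues local charts into a global chart, and Section \ref{seccurv} estimates the curvature.
\item Section \ref{secext} starts and continues the induction, and Section \ref{seccomplete} proves completeness.
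\item Section \ref{secexterior} deduces the exterior theorem.
\end{itemize}

\section{Preliminaries}\label{prelim}

Lowering $s$ or $\de$ weakens the norm \eqref{norm}, so we assume $3/2<s<2$ and $0<\de<1/2$. We set
\[
\mu:=\tfrac1{10}\big(s-\tfrac32\big),\qquad \ga:=\tfrac12-2\mu,\qquad p_0:=\tfrac32-4\mu .
\]
The constants
\[
K_1,\quad K_2,\quad K_3,\quad \ell^{-1},\quad n_0,\quad \Lambda,\quad (\de')^{-1},\quad \ep_0^{-1}
\]
are chosen in this order, each large in terms of $s$, $\de$ and the preceding ones. The data satisfy $\|(g,k)\|_{s,\de}\le\ep\le\ep_0$. Constants in $\les$ never depend on $\ep$, on the box, or on the step of the induction. We write $\les_\de$ when the constant is also independent of $\Lambda$ and $\de'$.

\subsection{Geometric set-up}

\subsubsection{Boxes}

On $\R^{1+3}$ we write $x=(t,\mathbf x)$, $r=|\mathbf x|$, and $|x|$ for the Euclidean norm. Let
\[
u=t-r,\quad v=t+r,\quad L=\pr_t+\pr_r,\quad \Lb=\pr_t-\pr_r,\quad S=x^\alpha\pr_\alpha=\tfrac12(vL+u\Lb).
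\]
On the axis, $\pr_r$ stands for a fixed spatial unit vector. In the region $\{t>-r/4,\ v>1\}$ we have $|u|\les v\simeq|x|$, and we define
\[
\De:=(u^2+v^{2\ga})^{1/2},\qquad \Om:=(v\De)^{1/2}.
\]
Let $e_1,e_2$ be orthonormal and orthogonal to $L,\Lb$. Let $\FF_x$ be the linear map sending $\pr_0+\pr_1$, $\pr_0-\pr_1$, $\pr_2$, $\pr_3$ to $\ell vL$, $\ell\De\Lb$, $\ell\Om e_1$, $\ell\Om e_2$. Then $\FF_x^*m=\ell^2\Om^2m$. The norm $|Y|_x:=|\FF_x^{-1}Y|$ satisfies
\begin{equation}\label{boxnorm}
\ell|Y|_x\simeq\frac{|Yu|}{\De}+\frac{|Yv|}{v}+\frac{|Y^\perp|}{\Om},
\end{equation}
where $Y^\perp$ is the angular part of $Y$.

\begin{df}
The \emph{box} of center $c$ and radius $K$ is $B_c(K):=\{c+\FF_cy:|y|<K\}$. Norms and derivatives on a box are always taken in the coordinates $y=(y^0,y')$, after dividing metrics by $\ell^2\Om(c)^2$.
\end{df}

This normalization preserves the vacuum equations, the wave gauge and the Poincar\'e group $\mathcal P$. With $\varrho:=2t+|x|\simeq v$ and a large constant $N$, we define the smooth function
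\[
\si:=\ell^{-1}\Big(\arsinh\frac{uv}{\varrho^{1+\ga}}+N\log\varrho\Big).
\]

\begin{lem}\label{boxes}
Let $t\ge-r/5$ and $v\ge2$ at $x$. The following hold with constants independent of $\ell$.
\begin{enumerate}
\item If $\ell|Z|_x$ is small, the values of $v$, $\De$ and $|\cdot|$ at $x$ and at $x+Z$ are comparable.
\item The derivatives of $\si$ of each positive order are bounded in box coordinates, and $Y\si\simeq|Y|_x$ for all future causal $Y$.
\item $S\si\simeq|S|_x\simeq\ell^{-1}$, and $\ell\si\simeq\log v$ for large $v$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $Y(uv)=-2m(x,Y)=vYu+uYv$ and $m(Y,Y)=|Y^\perp|^2-Yu\,Yv$. Hence \eqref{boxnorm} is equivalent to
\begin{equation}\label{boxnorm2}
\ell|Y|_x\simeq\frac{|m(x,Y)|}{\Om^2}+\frac{|Y|}{v}+\frac{|m(Y,Y)|^{1/2}}{\Om}.
\end{equation}
Moreover $|m(Z,Y)|\les\ell^2\Om^2|Z|_x|Y|_x$. So $v$ and $\Om^4=(uv)^2+v^{2+2\ga}$ change by a relative amount $O(\ell|Z|_x)$ from $x$ to $x+Z$, and so does the right side of \eqref{boxnorm2}. This proves 1. The same bounds show that the derivatives of $\ell\si$ of order $j\geq1$ are $O(\ell^j)$.

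With $\widetilde\Om^4:=(uv)^2+\varrho^{2+2\ga}\simeq\Om^4$, we compute
\[
\ell\,d\si=\frac{v\,du+u\,dv}{\widetilde\Om^2}+\Big(N-\frac{(1+\ga)uv}{\widetilde\Om^2}\Big)\frac{d\varrho}\varrho .
\]
Here $\pr_u\varrho\simeq\pr_v\varrho\simeq1$. For $N$ large this gives $\ell\pr_u\si\simeq\De^{-1}$, $\ell\pr_v\si\simeq v^{-1}$ and $\ell S\si\simeq1$. A future causal $Y$ has $Yu,Yv\ge0$ and $|Y^\perp|^2\le Yu\,Yv$, which proves 2. Finally, the $\arsinh$ term is at most $\log v+O(1)$ in absolute value.
\end{proof}

For $v<2$ we use Cartesian norms and put $\si=-\infty$. The sets $\{t\ge0,\ \si\le n\}$ are then compact for large $n$.

\subsubsection{Centers}

For each integer $n\ge n_0$, choose a finite set $\CC_n\subset\{\si=n,\ t\ge0\}$ of \emph{centers of level $n$} such that the boxes $B_c(1)$ cover $\{\si=n,\ t\ge0\}$. By Lemma \ref{boxes}, we can take them uniformly separated, so that the boxes $B_c(10K_3)$ of all levels have bounded overlap.

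A \emph{ray} is a half-line from the origin. For $c\in\CC_n$, let $V_c$ be the union of the rays meeting $\{\si=n\}\cap B_c(3)$, and let
\[
N_c:=V_c\cap\{|\si-n|<2\}\subset B_c(K_1).
\]
Two centers $c,c'$ are \emph{neighbors} if their levels differ by at most $1$ and $V_c\cap V_{c'}\neq\emptyset$. In that case $B_{c'}(3K_1)\subset B_c(K_2/2)$.

Let $(\chi_c)_{c\in\CC_n}$ be a partition of unity on $\{t\ge0\}\setminus\{0\}$ by functions constant along rays, with $\chi_c$ supported on the rays meeting $\{\si=n\}\cap B_c(2)$. Let $\beta\geq0$ be smooth, supported in $(-\frac34,\frac34)$, with $\sum_n\beta(\cdot-n)=1$. We set $\theta_c:=\chi_c\,\beta(\si-n)$. These functions can be chosen with bounded derivatives on $N_c$.

A center is \emph{initial} if it has level $n_0$ or satisfies $t\le r/4$. Otherwise it is \emph{evolved}. Let $\mathcal Z$ be the union of the rays which lie in no $V_c$ with $c$ evolved. It contains all rays with $t\le0.24\,r$.

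The \emph{data region} of an evolved center $c\in\CC_n$ is
\begin{equation}\label{dataregion}
U_c:=\{|y^0+K_3|<2,\ |y'|<K_3+10K_2\}\subset\{t>0,\ \si<n-10\}.
\end{equation}
To see the inclusion, write a point of $U_c$ as a past causal vector of length at least $K_3$ plus a vector of length $O(K_2)$. Lemma \ref{boxes} then applies, since $K_3\gg K_2$.

\subsection{Sobolev inequalities}

Let $2<\alpha<3$. We work on convex open subsets of $\R^4$ of bounded diameter which contain a ball of fixed radius. Then $H^\alpha\subset C^0$, and $H^{\alpha-1}\subset L^a$ for some $a>4$. Multiplication by $H^\alpha$ preserves $H^j$ for $0\le j\le\alpha$. We use Moser's estimate for $F(f)$, with $f$ bounded and $F$ smooth, and the tame estimates
\begin{equation}\label{tame}
\begin{split}
\|f\,\pr h\|_{H^{\alpha-1}}&\les\|f\|_{L^\infty}\|h\|_{H^\alpha}+\|h\|_{L^\infty}\|f\|_{H^\alpha},\\
\|h\circ T\|_{H^\alpha}&\les\|h\|_{H^\alpha}+\|h\|_{L^\infty}\|\pr T\|_{H^\alpha}\qquad\text{if }|\pr T-I|\le\tfrac12 .
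\end{split}
\end{equation}
These follow from the fractional Leibniz rule and the Gagliardo--Nirenberg inequalities, see \cite{Taylor}. For the second, one differentiates twice and uses that bi-Lipschitz maps preserve Sobolev spaces of order at most $1$.

The identity $\pr(T^{-1})=(\pr T)^{-1}\circ T^{-1}$ then gives $\|T^{-1}-\id\|_{H^{\alpha+1}}\les\|T-\id\|_{H^{\alpha+1}}$ when $T$ is $C^1$--close to $\id$. All these constants depend only on $\alpha$ and the domain. For $\alpha=2+\de$ they are therefore independent of $\de'$.

\subsection{Local existence and the initial layer}

In wave coordinates, the vacuum equations for $m+h$ become a system with scalar principal part,
\begin{equation}\label{reduced}
g^{\mu\nu}(h)\pr_\mu\pr_\nu h=q^{\mu\nu}(h)\pr_\mu h\,\pr_\nu h .
\end{equation}
Let $|h|_\alpha$ be the norm of its Cauchy data in $H^\alpha\times H^{\alpha-1}(\R^3)$. Smith and Tataru \cite{ST} prove the following for such equations and $\alpha>2$. If $|h|_\alpha\le1$, the solution exists on a fixed time interval, and $\pr h$ is bounded in $L^2_tL^\infty_x\cap L^\infty_tH^{\alpha-1}$ by a fixed constant. Moreover, solutions of $g^{\mu\nu}(h)\pr_\mu\pr_\nu\phi=0$ obey $\|\pr\phi\|_{L^2_tL^\infty_x}\les|\phi|_\alpha$, with data taken at any time in that interval.

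\begin{prop}\label{local}
Fix a bounded time interval $I\ni0$ and a ball in $\R^3$. If smooth data are supported in this ball and $|h|_{2+\de'}$ is small, then \eqref{reduced} has a smooth solution on $I$, and
\begin{align*}
\|\pr h\|_{L^2_tL^\infty_x}&\les|h|_{2+\de'},\\
\sup_{t\in I}\|(h,\pr_th)\|_{H^\alpha\times H^{\alpha-1}}+\|h\|_{H^\alpha(I\times\R^3)}&\le C_\alpha|h|_\alpha,\qquad 2\le\alpha<3,
\end{align*}
with $C_\alpha$ independent of $\de'$.
\end{prop}

\begin{proof}
A fixed dilation reduces $I$ to the interval given by \cite{ST} for the exponent $2+\de'$. The standard energy estimate bounds the supremum in $t$ by $C_\alpha\exp(C_\alpha\|\pr h\|_{L^1_tL^\infty_x})|h|_\alpha$, and it propagates smoothness. Duhamel's formula and the linear Strichartz estimate then give the first bound. So the exponential is at most $2$ for small data.

The equation also bounds $\pr_t^2\pr_xh$ in $L^2_tH^{\alpha-3}$. By interpolation, $\pr_xh\in H^{\alpha-1}(I\times\R^3)$. Using the equation once more, with the tame product estimates and the smallness of $\|h\|_{L^\infty}$, we obtain $\pr_t^2h\in H^{\alpha-2}(I\times\R^3)$ with the stated bound.
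\end{proof}

We will use the following standard fact. Let $\mathbb D\subset\M$ be a compact spacelike acausal disc. Then every globally hyperbolic vacuum development of the interior of $\mathbb D$ embeds isometrically in $\M$. Indeed, $\mathbb D$ extends to a Cauchy surface \cite{BS}, and $\M$ is the maximal development of that surface \cite{cbg}.

Choose $R_*$ so that the \emph{initial layer} $\mathcal L:=\{|t|<r/2+R_*\}$ contains $\{t\geq0,\ \si\le n_0+1\}$ and the boxes $B_c(10K_3)$ of all initial centers. Take wave gauge data on $t=0$ with lapse $1$ and shift $0$. Apply Proposition \ref{local} to a large ball and to each rescaled dyadic annulus, and patch the solutions by finite speed of propagation. We obtain an embedding $\iota:\mathcal L\to\M$.

For an initial center $c$, the metric $\iota^*\g=m+h$ satisfies on $B_c(10K_3)$
\begin{equation}\label{layer}
\|h\|_{H^{2+\de}}+\|\pr h\|_{L^2_tL^\infty_x}+\|\Rm\|_{L^\infty_tL^2_x}\les\ep\,v(c)^{-\frac{s-1}2}.
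\end{equation}
Here we used that $\De\simeq v$ on these boxes. The same estimate holds on the rest of $\{|t|<r/5+1\}\cup\{t\ge0,\ \si\le n_0+1\}$.

\subsection{Almost flat charts}

\begin{lem}[Rigidity]\label{rigid}
Let $U$ be convex and let $U'$ be its $1$--neighborhood. Let $\varphi:U\to\M$ be a local diffeomorphism and $\varphi':U'\to\M$ an embedding. Assume that $h=\varphi^*\g-m$ and $h'=\varphi'^*\g-m$ have $H^{2+\de'}$ norm at most $b$. Assume that $T=\varphi'^{-1}\circ\varphi$ is defined at some $y_0\in U$, with $1$--jet within $b'$ of that of the identity. If $b+b'$ is small, then $T$ is defined on $U$, and there is $P\in\mathcal P$ with $|P-\id|\les b+b'$ such that
\[
\|T-P\|_{H^{3+\de'}}\les b,\qquad \|T-\id\|_{H^{3+\de}}\les_\de1+\|h\|_{H^{2+\de}}+\|h'\|_{H^{2+\de}} .
\]
\end{lem}

\begin{proof}
Where it is defined, $T$ is an isometry. In terms of the Christoffel symbols,
\begin{equation}\label{isom}
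\pr^2T=\Gamma\,\pr T-(\Gamma'\circ T)\,\pr T\,\pr T .
\end{equation}
Suppose that $T$ is defined on $U_\la=y_0+\la(U-y_0)$ and that $|T-\id|+|\pr T-I|\le\frac12$ there. Then $\|\pr^2T\|_{L^a(U_\la)}\les b$ with $a>4$. Morrey's inequality improves the assumed bound to $O(b+b')$, uniformly in $\la\le1$. By continuity in $\la$, the bound holds on $U$.

The right side of \eqref{isom} has the form $F(h,h'\circ T,\pr T)\,\pr(h,h'\circ T)$. So \eqref{tame} gives, for $\alpha=2+\de'$ and $\alpha=2+\de$,
\[
\|\pr^2T\|_{H^{\alpha-1}}\les\|(h,h')\|_{H^\alpha}+\|(h,h')\|_{L^\infty}\big(1+\|\pr^2T\|_{H^{\alpha-1}}\big).
\]
The last term is absorbed. Thus $T$ is within $O(b)$ of an affine map in $H^{3+\de'}$. The linear part of this map preserves $m$ up to $O(b)$, so it is within $O(b)$ of a Lorentz transformation.
\end{proof}

\begin{lem}[Flat coordinates]\label{flat}
Let $U$ be convex, and let $\bar g=m+h$ be smooth on $\overline U$ with $b:=\|h\|_{H^{2+\de'}}$ small. There is a smooth map $\psi:U\to\R^4$ such that
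\[
\|\psi-\id\|_{H^{3+\de'}}\les b,\qquad\|\psi-\id\|_{H^{3+\de}}\les_\de\|h\|_{H^{2+\de}},\qquad\|\bar g-\psi^*m\|_{H^2}\les\|\Rm(\bar g)\|_{L^2}.
\]
\end{lem}

\begin{proof}
By Costabel and McIntosh \cite{CM}, there is an operator $\mathcal R$ from $j$--forms to $(j-1)$--forms on $U$, bounded from $H^\alpha$ to $H^{\alpha+1}$ for all $\alpha\ge0$, with $d\mathcal R+\mathcal Rd=\id$ in positive degree.

Let $\Gamma=(\Gamma^\mu_{\la\nu}dy^\la)$ be the connection matrix of $\bar g$, and let $a_0=\|\Rm(\bar g)\|_{L^2}$. Solve
\[
E=I+\mathcal R(E\Gamma)
\]
for a matrix $E\in H^{2+\de'}$ by a Neumann series. Iterating the equation shows that $E$ is smooth. By \eqref{tame}, $\|E-I\|_{H^\alpha}\les\|h\|_{H^\alpha}$ for $\alpha=2+\de'$ and $\alpha=2+\de$.

The covariant derivative $A:=dE-E\Gamma$ satisfies
\[
A=-\mathcal R\,d(E\Gamma)=-\mathcal R\big(A\wedge\Gamma+E(d\Gamma+\Gamma\wedge\Gamma)\big).
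\]
Since $H^1\subset L^4$ and $\|\Gamma\|_{L^4}\les b$, we obtain $\|A\|_{H^1}\les a_0$.

The connection is torsion free, so $d(E\,dy)=A\wedge dy$. Hence $\psi_0:=y+\mathcal R((E-I)dy)$ satisfies
\[
d\psi_0-E\,dy=-\mathcal R(A\wedge dy)=O(a_0)\quad\text{in }H^2 .
\]
The connection is metric, so $d(E\bar g^{-1}E^\top)=A\bar g^{-1}E^\top+E\bar g^{-1}A^\top$. Thus $E\bar g^{-1}E^\top$ equals its mean $G$ up to $O(a_0)$ in $H^2$. Choose a constant matrix $C=I+O(|G-m^{-1}|)$ with $C^\top mC=G^{-1}$. Then $\psi:=C\psi_0$ has the stated properties.
\end{proof}

\section{Main theorem}\label{secmain}

\subsection{Fundamental norms}

We define the weights
\begin{equation}\label{weights}
f:=v^{-p_0}\exp\Big(-\mu\arsinh\frac u{v^\ga}\Big),\qquad w^2:=f\,\Om^2,
\end{equation}
with $w=1$ for $v<2$. Since $\exp\arsinh(|u|/v^\ga)\le2\De/v^\ga$, we have
\begin{equation}\label{wbounds}
w^2\gtrsim v^{2\mu}\ \text{ everywhere},\qquad w^2\les v^{s-1-5\mu}\ \text{ for }t\le r/3 .
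\end{equation}
By Lemma \ref{boxes}, we can fix $\kappa>0$, depending only on $s$ and $\ell$, such that $w\gtrsim e^{8\kappa\si}$. We put
\[
\eta:=\ep^{1/8},\qquad b_n:=\eta\,e^{-\kappa n}.
\]
Let $|\Rm|_x$ be the size of the curvature components in the $m$--orthonormal frame $\FF_x/(\ell\Om)$. The $L^2$ norm of curvature is scale invariant in four dimensions. So the integral of $|\Rm|_x^2\,dx$ over a box is comparable to the squared $L^2$ norm of the curvature in box coordinates.

\subsection{Main theorem}

\begin{thm}[Global stability]\label{main}
There are $\ep_0,\de'>0$, depending only on $s$ and $\de$, with the following property. Let $(\R^3,g,k)$ be smooth vacuum data with $\|(g,k)\|_{s,\de}\le\ep\le\ep_0$. Then:
\begin{enumerate}
\item The maximal development $(\M,\g)$ is future and past causally geodesically complete.
\item There is a diffeomorphism $\Phi:\{t\ge0\}\to J^+(\Si)$ such that
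\[
\sup_x\|\Phi^*\g-m\|_{H^{2+\de'}(B_x(1))}\les\ep^{1/8},\qquad\int_{t\ge0}w^2\,|\Rm(\Phi^*\g)|_x^2\,dx\les\ep^2 .
\]
The supremum is over the boxes contained in $\{t\ge0\}$.
\end{enumerate}
\end{thm}

\begin{thm}[Exterior stability]\label{exterior}
Let $(\Si,g,k)$ be smooth vacuum data with an end $\{r\ge1\}$ on which the supremum in \eqref{norm} is finite. Let $\M_R\subset\M$ be the future domain of dependence of $\{r>R\}$, and let $C_R$ be the outgoing null cone which bounds it. There is $R_0$ such that:
\begin{enumerate}
\item $\M_{R_0}$ is covered by domains of dependence which, after a rescaling, embed isometrically in spacetimes given by Theorem \ref{main}.
\item Every future inextendible causal geodesic of $\M$ which stays in $\M_{R_0}$ is future complete.
\item For every $R>R_0$, the cone $C_R$ contains future complete null geodesics issuing from $\{r=R\}$.
\end{enumerate}
\end{thm}

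\begin{rk}
Smallness is only needed at the level of $L^2$ curvature. Suppose that the $H^{2+\de}\times H^{1+\de}$ norms in \eqref{norm} are bounded by a fixed polynomial in $R$, and that $\|(g,k)\|_{s,0}$ is small in terms of this polynomial. By interpolation, $\|(g,k)\|_{s_1,\de_1}$ is small for some $s_1>3/2$ and $\de_1>0$. So Theorem \ref{main} applies.
\end{rk}

\subsection{Main intermediate results}

\begin{df}\label{atlas}
An \emph{admissible atlas of order $n$} assigns to each center $c$ of level $j\le n$ an embedding $\varphi_c:B_c(K_2)\to\M$ and a smooth map $G_c:V_c\to\mathcal P$, constant along rays, with the following properties.
\begin{itemize}
\item[(A1)] The tensor $h_c:=\varphi_c^*\g-m$ satisfies
\[
\|h_c\|_{H^{2+\de'}}\le b_j^4,\qquad\|h_c\|_{H^{2+\de}}\le\Lambda^j,\qquad\int_{B_c(K_2)}|\pr h_c|\,|\Rm|^2\,dy\le\eta\,a_c^2 .
\]
The integral of $|\pr h_c|$ along any causal curve in the box is at most $\eta$.
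\item[(A2)] $G_c-\id$ and its derivatives up to order $5$ are at most $\eta$ on $N_c$.
\item[(A3)] If $c,c'$ are neighbors and $j$ is the lower of their levels, then $T_{cc'}:=\varphi_c^{-1}\circ\varphi_{c'}$ is defined on $B_{c'}(2K_1)$. For $x\in N_c\cap N_{c'}$, $y\in B_{c'}(2K_1)$, $i\le5$ and $l\le1$,
\[
\big|\pr_x^i\pr_y^l\big(G_c(x)T_{cc'}(y)-G_{c'}(x)y\big)\big|\le
\begin{cases}b_j^3&\text{if the levels are equal,}\\ b_j^2&\text{otherwise.}\end{cases}
\]
\item[(A4)] If $c$ is initial, $\varphi_c$ is $\iota$ composed with an element of $\mathcal P$. If $x\in V_c\cap\mathcal Z$, then $G_c(x)\circ\varphi_c^{-1}=\iota^{-1}$. At level $n_0$, $\varphi_c=\iota$ and $G_c=\id$.
\end{itemize}
Here $a_c:=\ep\,v(c)^{-(s-1)/2}$ for an initial center. For an evolved center, $a_c:=\|\Rm(\Phi^*\g)\|_{L^2(U_c)}$, where $\Phi$ is the map which Theorem M1 builds from the lower levels.
\end{df}

We set $D_n:=\{t\ge0,\ \si<n+\frac18\}\cup\{|t|<r/5+1\}$.

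\begin{m0}
There is an admissible atlas of order $n_0$.
\end{m0}

\begin{m1}
An admissible atlas of order $n$ determines an embedding $\Phi:D_n\to\M$ with causally convex image. It equals $\iota$ on $\mathcal Z\cap D_n$, on $\{|t|<r/5+1\}$ and where $\si\le n_0+\frac18$. Adding further levels does not change $\Phi$ on $D_n$. On convex subsets of $D_n$ of bounded size in box coordinates,
\begin{equation}\label{Phibounds}
\|\Phi^*\g-m\|_{H^{2+\de'}}\les\eta,\qquad\|\Phi^*\g-m\|_{H^{2+\de}}\les_\de\Lambda^n .
\end{equation}
If $c$ has level $j\le n$, then $\varphi_c^{-1}\circ\Phi=\id+O(\eta)$ in $C^1$ near the points of $D_n$ which lie in $\operatorname{supp}\theta_c$ or in $N_c\cap\{\si=j\}$.
\end{m1}

\begin{m2}
For an admissible atlas of order $n$,
\[
\int_{t\ge0,\ \si\le n-1}w^2\,|\Rm(\Phi^*\g)|_x^2\,dx\les\ep^2 .
\]
\end{m2}

\begin{m3}
Every admissible atlas of order $n$ extends to one of order $n+1$.
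\end{m3}

\begin{m4}
If the atlas is defined at all levels, then $(\{t\ge0\},\Phi^*\g)$ is future causally geodesically complete.
\end{m4}

\subsection{Proof of the main theorem}

Theorems M0 and M3 give an atlas at all levels. Theorems M1 and M2 give an embedding $\Phi$ of $\{t\ge0\}$ with the stated bounds. Every point of $J^+(\Si)$ lies on a future causal geodesic issuing from $\Si$. By Theorem M4, such a geodesic is complete and stays in the image of $\Phi$. Hence this image is $J^+(\Si)$, and $\M$ is future causally geodesically complete. Replacing $k$ by $-k$ gives past completeness. This proves Theorem \ref{main}.\qed

\section{The global chart (Theorem M1)}\label{secchart}

By (A2) and (A3), the maps $T_{cc'}$ are $O(\eta)$--close to $\id$ in $C^1$. So Lemma \ref{rigid} gives $P_{cc'}\in\mathcal P$ with
\begin{equation}\label{TP}
\|T_{cc'}-P_{cc'}\|_{C^1}\les b_j^4,\qquad\|T_{cc'}-\id\|_{H^{3+\de'}}\les\eta,\qquad\|T_{cc'}-\id\|_{H^{3+\de}}\les_\de\Lambda^n .
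\end{equation}
If both centers are initial, we take $P_{cc'}=T_{cc'}$.

For $t\ge0$ and $n_0\le\si<n+\frac14$, we define $p=\Phi(x)$ by the equation
\begin{equation}\label{defPhi}
\sum_c\theta_c(x)\,G_c(x)\big(\varphi_c^{-1}(p)\big)=x .
\end{equation}
On a small ball of fixed radius, the centers which occur in the sum are neighbors of one another. Fix one of them, $c'$, and write $p=\varphi_{c'}(y)$. The left side of \eqref{defPhi} becomes $\sum_c\theta_c(x)G_c(x)T_{cc'}(y)$, which is $y+O(\eta)$ in $C^1$ as a function of $(x,y)$. So there is a unique solution $y=x+O(\eta)$, and $p$ does not depend on $c'$.

By the implicit function theorem, we can also solve for $x$:
\[
x=\mathcal H\big(y,(T_{cc'}(y)-y)_c\big).
\]
Here $\mathcal H$ is bounded in $C^5$, and $\mathcal H(y,0)=y+O(\eta)$ in $C^5$, by (A2). Moser's estimate and \eqref{TP} bound $\Phi^{-1}\circ\varphi_{c'}-\id$ by $O(\eta)$ in $H^{3+\de'}$ and by $C_\de\Lambda^n$ in $H^{3+\de}$. The same holds for the inverse map. Together with (A1) and \eqref{tame}, this proves \eqref{Phibounds}. It also proves the last assertion of the theorem, because at the points in question $c$ is a neighbor of $c'$.

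By (A4), the solution of \eqref{defPhi} is $\iota(x)$ when $x\in\mathcal Z$ or $\si\le n_0+\frac14$. So we can extend $\Phi$ by $\iota$ to the rest of $D_n$, where \eqref{layer} applies. The functions $\theta_c$ of higher level vanish for $\si\leq n+\frac14$.

It remains to see that the local diffeomorphism $\Phi$ is an embedding. By \eqref{Phibounds} and Lemma \ref{boxes},
\begin{equation}\label{causal}
Y\si\simeq|Y|_x\qquad\text{for all future $\Phi^*\g$--causal }Y .
\end{equation}
In the part of $D_n$ where \eqref{layer} applies, $t$ is a time function. Hence every inextendible causal curve in $D_n$ crosses $\{t=0\}$ exactly once. So $(D_n,\Phi^*\g)$ is a globally hyperbolic development of the data, and it embeds in $\M$ with causally convex image. This embedding and $\Phi$ are local isometries which agree near $\{t=0\}$. They therefore coincide.\qed

\section{Curvature estimates (Theorem M2)}\label{seccurv}

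Let $Q$ be the Bel--Robinson tensor of a Weyl field $W$. It is symmetric and traceless, and it is nonnegative on future causal vectors. For a unit timelike vector $Y$, $Q(Y,Y,Y,Y)$ is comparable to the squared size of $W$ in an orthonormal frame containing $Y$. For the curvature of a vacuum spacetime, $Q$ is divergence free. See \cite[Chapter 7]{CK}.

\subsection{The multiplier}

Define $\la_0>1$ by $3\la_0\ga=\frac32-5\mu$. We use the Lipschitz vectorfield
\[
X:=S+\varkappa\,\pr_t=\tfrac12(v+\varkappa)L+\tfrac12(u+\varkappa)\Lb,\qquad\varkappa:=\la_0(v^\ga-u)_+ .
\]
For $u\le v^\ga$ we have $u+\varkappa=v^\ga+(\la_0-1)(v^\ga-u)$. Hence, everywhere,
\begin{equation}\label{X}
u+\varkappa\simeq\De,\qquad v+\varkappa\simeq v,\qquad X-v^\ga\pr_t\ \text{ is future causal or zero}.
\end{equation}
In box coordinates, $X$ is uniformly timelike, and $X$ and $\log f$ are uniformly Lipschitz.

\begin{prop}\label{multiplier}
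In Minkowski spacetime, for any Weyl field $W$ and almost everywhere,
\[
Q(X,X,X,\nabla f)+3f\,Q_{\alpha\beta\mu\nu}\nabla^\alpha X^\beta X^\mu X^\nu\gtrsim w^2|W|_x^2 .
\]
\end{prop}

\begin{proof}
Since $\nabla u=-L$ and $\nabla v=-\Lb$, we have
\[
\nabla\log f=\frac\mu\De L+\frac1v\Big(p_0-\frac{\mu\ga u}\De\Big)\Lb,\qquad\nabla\varkappa=\la_0\mathbf 1_{u<v^\ga}\big(L-\ga v^{\ga-1}\Lb\big).
\]
Also $\nabla^\alpha S^\beta=m^{\alpha\beta}$ and $Q$ is traceless. So the second term in the statement equals $3fQ(X,X,\pr_t,\nabla\varkappa)$.

The $L$ component of $\nabla\varkappa$ contributes a nonnegative amount. For the $\Lb$ component, \eqref{X} gives $v^\ga Q(X,X,\pr_t,\Lb)\le Q(X,X,X,\Lb)$. Thus the left side is at least
\[
f\Big(\frac\mu\De\,Q(X,X,X,L)+\frac{p_0-\mu\ga-3\la_0\ga}v\,Q(X,X,X,\Lb)\Big).
\]
We have $p_0-\mu\ga-3\la_0\ga=\mu(1-\ga)>0$. By \eqref{X}, this expression is comparable to $f\Om^{-2}Q(X,X,X,X)\simeq f\Om^2|W|_x^2$.
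\end{proof}

\subsection{End of the proof of Theorem M2}

In the chart $\varphi_c$, define the future causal current
\[
J_c^\alpha:=-f\,Q^\alpha{}_{\beta\mu\nu}X^\beta X^\mu X^\nu .
\]
Here $Q$ is the Bel--Robinson tensor of $\varphi_c^*\g$, while $f$ and $X$ are given by the formulas above. Since $Q$ is divergence free, $-\Div J_c$ is the expression in Proposition \ref{multiplier}, computed with $m+h_c$.

Passing to an orthonormal frame, and replacing $m+h_c$ by $m$, produces errors of relative size $O(|h_c|+|\pr h_c|)$. So there is $c_0>0$ such that
\[
-\Div J_c\ge\big(c_0-C|\pr h_c|\big)\,w^2|\Rm|_x^2 .
\]
We transport these currents to $D_n$ by $\Phi^{-1}\circ\varphi_c$ and set $J:=\sum_c\theta_cJ_c$. The transition maps are $O(\eta)$--close to $\id$ in $C^1$, so $|J_c-J_{c'}|_x\les\eta\,w^2|\Rm|_x^2$ on overlaps. Since $\sum_cd\theta_c=0$, we obtain, after decreasing $c_0$,
\begin{equation}\label{divJ}
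-\Div J\ge\Big(c_0-C\sum_c\theta_c|\pr h_c|\Big)w^2|\Rm|_x^2 .
\end{equation}

Let $\zeta=\zeta_1(\si)\zeta_2(\si)$. Here $\zeta_1$ increases from $0$ to $1$ on $[n_0,n_0+\frac18]$, and $\zeta_2$ decreases from $1$ to $0$ on $[n-1,n]$. We integrate $\Div(\zeta J)$ over $\{t\ge0\}$. There are three terms besides $\zeta\Div J$.
\begin{itemize}
\item The term containing $\zeta_2'$ has the good sign, because $J\si\ge0$.
\item The term containing $\zeta_1'$ is $O(\ep^2)$, by \eqref{layer}.
\item By \eqref{wbounds}, the flux through $\{t=0\}$ is bounded by
\[
\int_{t=0}(1+r)\,w^2|\Rm|_x^2\,d\mathbf x\les\sum_{R\ \mathrm{dyadic}}R^{s-1-5\mu}\,\ep^2R^{1-s}\les\ep^2 .
\]
\end{itemize}
Let $\mathcal E$ be the integral in Theorem M2. Its part in $\{\si\le n_0+\frac18\}$ is $O(\ep^2)$. So \eqref{divJ} and (A1) give
\[
\mathcal E\les\ep^2+\eta\sum_{\mathrm{level}(c)\le n}w(c)^2a_c^2 .
\]
A bounded number of initial centers lie in each dyadic range of $v$. By \eqref{wbounds}, they contribute $O(\ep^2)$ to the sum. The regions $U_c$ of the evolved centers have bounded overlap, and they lie in $\{\si\le n-1\}$ by \eqref{dataregion}. They contribute $O(\mathcal E)$.

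Thus $\mathcal E\les\ep^2+\eta\,\mathcal E$. Since $\mathcal E$ is finite, $\mathcal E\les\ep^2$.\qed

\section{Initialization and extension (Theorems M0 and M3)}\label{secext}

\subsection{The initial centers (Theorem M0)}

For an initial center of level $j$, \eqref{wbounds} gives $a_c\les\ep e^{-8\kappa j}$. So \eqref{layer} shows that $\iota$ satisfies (A1), with a positive power of $\ep$ to spare in each bound. Taking $\varphi_c=\iota$ and $G_c=\id$ at level $n_0$ proves Theorem M0.\qed

\subsection{Transport along rays}

The Lie algebra of $\mathcal P$ consists of the Killing fields of $m$. For such a field $\xi$, let $\|\xi\|_x$ be the sum of $|\xi(x)|_x$ and the operator norm of $\pr\xi$ with respect to $|\cdot|_x$. For a $1$--form $\om$ with values in this Lie algebra, let
\[
[\om]_x:=\sup\big\{\|\pr^i\om_x(Y_0;Y_1,\dots,Y_i)\|_x\ :\ i\le4,\ |Y_0|_x,\dots,|Y_i|_x\le1\big\}.
\]

\begin{lem}\label{transport}
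Assume that $\om_{\la x}(\la Y)=\om_x(Y)$ for all $\la>0$, and that $\om(S)=0$. Then $[\om]_x\les[\om]_{\la x}$, uniformly for $0<\la\le1$ with $v(\la x)\ge2$.
\end{lem}

\begin{proof}
Let $\nu^2:=\De(\la x)/(\la\De(x))$. Then $\nu\ge1$ and $\la\nu^2\le1$. With the same $e_1,e_2$ at both points, $\FF_x^{-1}\FF_{\la x}$ multiplies the $L$, angular and $\Lb$ directions by $\la$, $\la\nu$ and $\la\nu^2$. In particular $|\cdot|_x\le|\cdot|_{\la x}$.

This map is a dilation times a boost, and the boost acts on the Lorentz algebra with eigenvalues $\nu^{-1},1,\nu$. Using also $\xi(x)=\xi(\la x)+(1-\la)\,\pr\xi\cdot x$ and $|S|_x\simeq\ell^{-1}$, we obtain
\begin{equation}\label{killing}
\|\xi\|_x\les\nu\,\|\xi\|_{\la x}.
\end{equation}

We recover the factor $\nu$ from the arguments of $\om$. Write each $Y$ with $|Y|_x\le1$ as a bounded multiple of $S$ plus a vector $Y'$ with $Y'v=0$. Then $|\la Y'|_{\la x}\les\nu^{-1}$. Homogeneity and $\om(S)=0$ give
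\begin{align*}
\pr^i\om(Y_0;S,Y_2,\dots,Y_i)&=-i\,\pr^{i-1}\om(Y_0;Y_2,\dots,Y_i),\\
\pr^i\om(S;Y_1,\dots,Y_i)&=-\sum_l\pr^{i-1}\om(Y_l;Y_1,\dots,\widehat{Y_l},\dots,Y_i).
\end{align*}
By induction on $i$, it suffices to treat terms in which all arguments are of the type $Y'$. For these,
\[
\pr^i\om_x(Y_0';Y_1',\dots,Y_i')=\pr^i\om_{\la x}(\la Y_0';\la Y_1',\dots,\la Y_i')
\]
has norm $O(\nu^{-1})[\om]_{\la x}$ at $\la x$. We conclude by \eqref{killing}.
\end{proof}

\subsection{Extension argument (Theorem M3)}

Suppose that an admissible atlas of order $n$ is given. We construct provisional charts at level $n+1$, then the maps $G_c$, and finally we normalize both. Rays with $t<0$ lie in $\mathcal Z$. On them we put $G_c=\id$, and all the assertions below follow from (A4).

\medskip\noindent\textbf{Step 1. New charts.}
For an initial center $c\in\CC_{n+1}$ we take $\varphi_c=\iota$.

Let $c\in\CC_{n+1}$ be evolved. By \eqref{dataregion} and Theorem M2,
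\[
a_c\les\ep/w(c)\les\ep\,e^{-8\kappa n}.
\]
Apply Lemma \ref{flat} to $\Phi^*\g$ on $U_c$. The map $\psi$ is $O(\eta)$--close to $\id$ in $C^1$. So $\widetilde h:=(\Phi\circ\psi^{-1})^*\g-m$ is defined on $\{|y^0+K_3|<1,\ |y'|<K_3+9K_2\}$. By \eqref{Phibounds} and \eqref{tame}, it satisfies
\[
\|\widetilde h\|_{H^2}\les a_c,\qquad\|\widetilde h\|_{H^{2+\de}}\les_\de\Lambda^n .
\]
By Fubini's theorem, there is a slice $\{y^0=\tau\}$, with $|\tau+K_3|<1$, on which $(\widetilde h,\pr_0\widetilde h)$ obeys both bounds, in $H^2\times H^1$ and in $H^{2+\de}\times H^{1+\de}$.

On this slice, keep $\widetilde h$ and $\pr_0\widetilde h_{ij}$, and redefine $\pr_0\widetilde h_{0\alpha}$ by the wave gauge condition. This changes neither the induced metric nor the second fundamental form. It also preserves both bounds, since $H^2(\R^3)$ multiplies $H^1$ and $H^{1+\de}$. After a cutoff outside $\{|y'|\le K_3+8K_2\}$, we have data for \eqref{reduced} with
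\begin{equation}\label{twonorms}
|h|_2\les a_c,\qquad|h|_{2+\de}\le C_\de\Lambda^n .
\end{equation}
The constant $C_\de$ depends on neither $\Lambda$ nor $\de'$. We now fix these two parameters. First take $\Lambda$ much larger than $C_\de$ and than the constant $C_{2+\de}$ of Proposition \ref{local}, multiplied together. Then take $\de'$ with
\[
\de'/\de\le\tfrac14,\qquad\Lambda^{\de'/\de}\le e^{2\kappa}.
\]
Interpolation in \eqref{twonorms} gives
\begin{equation}\label{interp}
|h|_{2+\de'}\les\big(\ep e^{-8\kappa n}\big)^{1-\de'/\de}\Lambda^{n\de'/\de}\le\ep^{3/4}e^{-4\kappa n}\ll b_{n+1}^4 .
\end{equation}
So Proposition \ref{local} applies. The solution $m+h$ is a globally hyperbolic vacuum metric on the convex set
\[
\mathcal O:=\big\{|y'|+(1+K_3^{-1})|y^0-\tau|<K_3+7K_2\big\}\supset B_c(2K_2).
\]

Let $\mathbb D=\{y^0=\tau,\ |y'|\le K_3+7K_2\}$. We claim that $\Phi(\psi^{-1}(\mathbb D))$ is acausal in $\M$. A causal curve joining two of its points stays in $\Phi(D_n)$, by causal convexity. By \eqref{causal}, it stays in a box $B_c(CK_3)$, where $\Phi^*\g=m+O(\eta)$. This is impossible, because $\psi^{-1}(\mathbb D)$ is a graph over $y'$ of slope $O(\eta)$.

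Hence there is an isometric embedding $\varphi_c:(\mathcal O,m+h)\to\M$. It agrees to first order with $\Phi\circ\psi^{-1}$ on the interior of $\mathbb D$. Proposition \ref{local}, \eqref{twonorms} and \eqref{interp} give (A1) on $B_c(2K_2)$, with a large factor to spare. For the third bound in (A1), we use
\[
\int|\pr h|\,|\Rm|^2\les\|\pr h\|_{L^1L^\infty}\|\Rm\|_{L^\infty L^2}^2\les b_{n+1}^4\,a_c^2 .
\]

\medskip\noindent\textbf{Step 2. Transition maps.}
For each $c\in\CC_{n+1}$, there is a point $y_*=(-K_3,0)+O(1)$ at which the $1$--jet of $\varphi_c^{-1}\circ\Phi$ is within $O(\eta)$ of the identity. If $c$ is evolved, take $y_*=\psi^{-1}(\tau,0)$. If $c$ is initial, take $y_*=(-K_3,0)$. Indeed, moving from $c$ to this point lowers $t/r$ by an amount comparable to $\ell K_3$. So $y_*$ is an interior point of $\mathcal Z$, and $\Phi=\iota$ near it.

Let $z\in N_c\cap\{\si=n\}$. The segment from $y_*$ to $z$ is uniformly timelike. So a convex neighborhood of it, of fixed thickness, lies in $D_n$. By Lemma \ref{rigid}, the $1$--jet of $\varphi_c^{-1}\circ\Phi$ at $z$ is within $O(\eta)$ of the identity.

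Now let $c'$ be a neighbor of $c$, and take $z$ on a common ray. The same statement holds for $\varphi_{c'}^{-1}\circ\Phi$ at $z$. This is Theorem M1 if $c'$ has level $n$, and it was just proved if $c'$ has level $n+1$. We apply Lemma \ref{rigid} to the two charts, in both orders. It shows that their transition maps are defined on boxes of radius $3K_1$, and that
\begin{equation}\label{newTP}
\|T_{cc'}-P_{cc'}\|_{C^1}\les b_n^4,\qquad|P_{cc'}-\id|\les\eta ,
\end{equation}
for some $P_{cc'}\in\mathcal P$. Again we take $P_{cc'}=T_{cc'}$ if both centers are initial.

\medskip\noindent\textbf{Step 3. The maps $G_{c'}$.}
Fix a smooth retraction $\Pi$ onto $\mathcal P$, defined on affine maps close to the identity. For $c'\in\CC_{n+1}$ and $x\in V_{c'}$ we set, in the box coordinates of $c'$,
\begin{equation}\label{defG}
\overline G_{c'}(x):=\sum_{c\in\CC_n}\chi_c(x)\,G_c(x)P_{cc'},\qquad G_{c'}(x):=\Pi\big(\overline G_{c'}(x)\big).
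\end{equation}
This map is constant along rays, and it is $\id+O(\eta)$ in $C^5$. It equals $\id$ on $\mathcal Z$, by (A4).

In the rest of this step, all estimates include five derivatives in $x$. By (A3) at level $n$ and \eqref{newTP}, any two of the maps $G_cP_{cc'}$ which occur at $x$ differ by $O(b_n^3)$. The distance from an average of points of $\mathcal P$ to its image under $\Pi$ vanishes to second order when these points coincide. Hence $G_{c'}=\overline G_{c'}+O(b_n^6)$. Using \eqref{newTP} again, we obtain
\begin{equation}\label{common}
G_{c'}(x)\circ\varphi_{c'}^{-1}=\sum_{c\in\CC_n}\chi_c(x)\,G_c(x)\circ\varphi_c^{-1}+O(b_n^4).
\end{equation}
This holds on a ball of fixed radius around the point of level $n$ on the ray of $x$.

The sum in \eqref{common} does not depend on $c'$, and it is within $O(b_n^3)$ of each $G_c(x)\circ\varphi_c^{-1}$ which occurs. More generally, by (A3), it is within $O(b_n^3)$ of $G_c(x)\circ\varphi_c^{-1}$ whenever $c\in\CC_n$ and $x\in V_c$. So on this ball the expression in (A3) is $O(b_n^4)$ for two centers of level $n+1$. It is $O(b_n^3)$ for centers of levels $n$ and $n+1$.

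By \eqref{newTP}, this expression is affine in $y$ up to $O(b_n^4)$ in $C^1$. So the same bounds hold on the whole box, with one derivative in $y$. This gives (A3), with room to spare.

\medskip\noindent\textbf{Step 4. Normalization.}
For $c\in\CC_{n+1}$, replace $\varphi_c$ by $\varphi_c\circ G_c(c)^{-1}$ and $G_c$ by $G_c\,G_c(c)^{-1}$. This does not change $G_c(x)\circ\varphi_c^{-1}$. Since $G_c(c)=\id+O(\eta)$, properties (A1), (A3) and (A4) hold for the new objects. We now have $G_c(c)=\id$, and it remains to prove (A2).

For any center, let $\om_c:=dG_c\,G_c^{-1}$. This form satisfies the hypotheses of Lemma \ref{transport}. Fix $c\in\CC_{n+1}$ and $x\in N_c$. For $n_0\le j\le n$, choose $c_j\in\CC_j$ with $x\in V_{c_j}$, and put $c_{n+1}=c$. Let $x_j$ be the point of level $j$ on the ray of $x$.

By (A3) and the first bound in \eqref{TP}, which now also holds for $j=n$, we have near $x_j$
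\[
G_{c_{j+1}}=E_j\,G_{c_j}P_{c_jc_{j+1}},\qquad E_j=\id+O(b_j^2)\ \text{ in }C^5 .
\]
Therefore $\om_{c_{j+1}}=dE_j\,E_j^{-1}+E_j\,\om_{c_j}E_j^{-1}$. By (A2) at level $j$,
\[
[\om_{c_{j+1}}-\om_{c_j}]_{x_j}\les b_j^2 .
\]
Since $\om_{c_{n_0}}=0$, Lemma \ref{transport} gives
\[
[\om_c]_x\les\sum_jb_j^2\les\eta^2 .
\]
(For the last few $j$, the boxes at $x$ and $x_j$ are comparable, so the order of these points on the ray does not matter.) We integrate $dG_c=\om_cG_c$ from $c$. This gives $G_c=\id+O(\eta^2)$ in $C^5(N_c)$, which proves (A2) and Theorem M3.\qed

\section{Geodesic completeness (Theorem M4)}\label{seccomplete}

We write $\g$ for $\Phi^*\g$. Let $z(\la)$ be a future inextendible causal geodesic in $\{t\ge0\}$, with an affine parameter. By \eqref{causal} and the compactness of $\{t\geq 0,\ \si\le n\}$, we have $\si\to\infty$ along $z$. Suppose that $\la$ stays bounded.

Let $X_c$ be the vectorfield $X$ of the chart $\varphi_c$, transported by $\Phi^{-1}\circ\varphi_c$. By \eqref{X} and \eqref{causal},
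\[
E:=-\sum_c\theta_c\,\g(X_c,\dot z)\simeq\Om^2\dot\si .
\]
In Minkowski spacetime, for future causal $Y$, \eqref{X} and $\la_0\ga<\frac12$ give
\[
-m(\nabla_YX,Y)=-m(Y,Y)-(Y\varkappa)\,m(\pr_t,Y)\le-m(Y,Y)-\frac{Yv}{2v}\,m(X,Y).
\]
We use this inequality in each chart, with three remarks.
\begin{itemize}
\item The vector $\dot z$ is within $O(\eta)|\dot z|_x$ of an $m$--causal vector, and $|X_c-X_{c'}|_x\les\eta$.
\item Near the support of $\varkappa$, $v$ is smooth, so $\dot v/v$ changes by $O(\eta)\dot\si$ from one chart to another.
\item Elsewhere, the term $Y\varkappa$ is absent, and $\dot v/v\ge-C\eta\dot\si$.
\end{itemize}
It follows that, almost everywhere,
\[
\dot E\le|\g(\dot z,\dot z)|+\Big(\frac{\dot v}{2v}+C\Big(\eta+\sum_c\theta_c|\pr h_c|\Big)\dot\si\Big)E ,
\]
where the coefficient of $E$ is nonnegative.

The curve meets a bounded number of the supports of the $\theta_c$ at each level. So (A1) gives $\int\sum_c\theta_c|\pr h_c|\,\dot\si\,d\la\les\eta\,\si$. By Gronwall's inequality and $\ell\si\simeq\log v$,
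\[
E\les v^{1/2}e^{C\eta\si}\les v^{3/4},
\]
with a constant depending on the geodesic. Since $\Om^2\ge v$, the derivative $\dot\si$ is bounded. This contradicts $\si\to\infty$.\qed

\section{Exterior stability (Theorem \ref{exterior})}\label{secexterior}

Replacing $(g,k)$ by $(g(R\,\cdot),Rk(R\,\cdot))$ only rescales the development. Taking $R$ large, we may assume that the weighted norm of the data on $\{r>\frac14\}$ is at most $\ep$, with $\ep$ as small as we wish. For $\om\in\mathbb S^2$, let $\Gamma_\om$ be the closed convex cone of vectors which make an angle at most $\frac1{100}$ with $-\om$. Let $\mathcal K_\om:=\{r\le1\}+\Gamma_\om$.

\subsection{Extension of the data}

\begin{lem}\label{fill}
For every $\om$, there are smooth vacuum data on $\R^3$, of norm $O(\ep)$ in \eqref{norm}, which agree with $(g,k)$ outside $\mathcal K_\om$.
\end{lem}

\begin{proof}
We follow \cite{MT}. Use the unknowns $U=(H,\pi)$, where $H=(g-e)-\tr_e(g-e)\,e$ and $\pi=k-(\tr_ek)\,e$. The constraints \eqref{constraints} become
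\[
\mathfrak C(U):=(\pr_i\pr_jH^{ij},\pr_i\pi^{ij})+\mathcal N(U)=0,
\]
with $\mathcal N$ at least quadratic. Let $\mathcal X$ be the Banach space defined by \eqref{norm}. Let $\mathcal Y$ be the analogous space modeled on $H^\de$, with decay $r^{-(s+3)/2}$. Then $\mathcal N:\mathcal X\to\mathcal Y$ is smooth near $0$.

Take $\chi\in C^\infty(\mathbb S^2)$ supported in $\Gamma_\om$, with integral $1$. Put $V^i=\chi(\mathbf x/r)\,\mathbf x^i/r^3$, so that $\pr_iV^i$ is the Dirac mass $\boldsymbol\de_0$. The symmetric kernels
\[
K^{ij}=\mathbf x^iV^j,\qquad K^{ij}_l=V^i\de^j_l+V^j\de^i_l-\pr_lK^{ij}
\]
satisfy $\pr_i\pr_jK^{ij}=\boldsymbol\de_0$ and $\pr_iK^{ij}_l=\de^j_l\,\boldsymbol\de_0$. They are supported in $\Gamma_\om$, smooth away from $0$, and homogeneous of degrees $-1$ and $-2$.

Convolution with these kernels is a right inverse $\mathcal S$ of the linear part of $\mathfrak C$. It maps $\mathcal Y$ to $\mathcal X$. This follows from the Calder\'on--Zygmund theory near the diagonal, and from direct integration away from it, since $0<\frac{s-1}2<1$.

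Let $U_0$ be the given data, cut off so as to vanish for $r\le\frac12$ and to be unchanged for $r\ge\frac34$. Then $F:=\mathfrak C(U_0)$ is supported in $\{r\le1\}$. The contraction principle solves
\[
U_1=-\mathcal S\big(F+\mathcal N(U_0+U_1)-\mathcal N(U_0)\big),
\]
with $\|U_1\|_{\mathcal X}\les\ep$ and $U_1$ supported in $\mathcal K_\om$. Then $\mathfrak C(U_0+U_1)=0$.

It remains to see that $U_1$ is smooth. Near a point $\mathbf x$, the iterates depend only on $F$ and on the values of $U_0$ near the bounded set $\mathcal K_\om\cap(\mathbf x-\Gamma_\om)$. So we may cut off $U_0$ far away and assume that it has compact support. The map $(U_0,F)\mapsto U_1$ is smooth and commutes with small translations. The translates of $(U_0,F)$ depend smoothly on the translation parameter. Hence so do those of $U_1$, and $U_1$ is smooth.
\end{proof}

\subsection{Past cones in the exterior}

For $R_0\ge100$, the closed set
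\[
H_\om:=\{r\ge R_0,\ \angle(\mathbf x,\om)\le3.1\}
\]
is disjoint from $\mathcal K_\om$.

\begin{lem}\label{angle}
There is $R_0\ge100$ such that the following holds in Theorem \ref{main}, for $\ep$ small. If $p=\Phi(t,\mathbf x)$ and $J^-(p)\cap\Si$ does not meet $\{r<R_0\}$, then $J^-(p)\cap\Si\subset H_{\mathbf x/r}$.
\end{lem}

\begin{proof}
Let $R_0=R_1+1$ with $R_1$ large. The set $\{t\ge0,\ v\le R_1\}$ lies in the causal future of $\{r<R_0\}$, because $\pr_t$ is timelike there. So does every point with $u\ge v^\ga$. To see this, follow to the past the radial curve on which $u/v^\ga$ is constant, and then the axis if it is reached. Both curves are uniformly timelike in box coordinates. Thus $u\le v^\ga$ and $v\ge R_1$ on $J^-(p)\cap\{t\geq0\}$.

In this region let $\Theta:=3(z/v)^{1/2}$, where $z:=100v^\ga-u\simeq\De$. Since $\pr_vz\le\frac{50}{99}\frac zv$, we have
\[
-\pr_u\Theta=\frac\Theta{2z},\qquad-\pr_v\Theta\ge\frac{49}{99}\,\frac\Theta{2v},\qquad 2\sqrt{\pr_u\Theta\,\pr_v\Theta}\ge\frac{2.11}v\ge\frac{1.05}r .
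\]
For a future $m$--causal $Y$, it follows that $-Y\Theta\ge1.05\,|Y^\perp|/r$. Also $-Y\Theta\simeq(\De/v)^{1/2}|Y|_x$, and this quantity bounds $|Y^\perp|/r$ for all $Y$. So the inequality $-Y\Theta\ge|Y^\perp|/r$ survives an $O(\eta)$ perturbation of the metric.

The angle swept by a causal curve from $\Si$ to $p$ is therefore at most the value of $\Theta$ on $\Si$. This value is $3(1+100v^{\ga-1})^{1/2}\le3.1$.
\end{proof}

\subsection{End of the proof of Theorem \ref{exterior}}

Let $\M^\om$ be the complete development of the data of Lemma \ref{fill}. The domains of dependence of $\R^3\setminus\mathcal K_\om$ in $\M$ and in $\M^\om$ are isometric, and we identify them with one open set $\mathcal U_\om$. Let
\[
F_\om:=\{p\in J^+(\Si):J^-(p)\cap\Si\subset H_\om\}\subset\mathcal U_\om .
\]
The set $J^-(p)\cap\Si$ is lower semicontinuous in $p$. So $F_\om$ is closed in both $\M$ and $\M^\om$, and $\{(p,\om):p\in F_\om\}$ is closed in $\M\times\mathbb S^2$.

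\emph{Proof of 1.} The set $F:=\M_{R_0}\cap\bigcup_\om F_\om$ is nonempty and closed in $\M_{R_0}$. It is also open. Indeed, the points of $\M_{R_0}$ near a point of $F_\om$ lie in $\mathcal U_\om$, and Lemma \ref{angle}, applied in $\M^\om$, puts each of them in some $F_{\om'}$. Since $\M_{R_0}$ is connected, $F=\M_{R_0}$. So the sets $\mathcal U_\om$ cover $\M_{R_0}$.

\emph{Proof of 2.} Let $z(\la)$ be a future inextendible causal geodesic in $\M_{R_0}$. The sets $\{\om:z(\la)\in F_\om\}$ are nonempty, compact and decreasing in $\la$. So $z$ lies in a single $F_\om$. If $z$ were incomplete, it would have a future endpoint in the complete spacetime $\M^\om$. This endpoint would lie in $F_\om\subset\M$, a contradiction.

\emph{Proof of 3.} Fix $R>R_0$ and $\om$, and work in $\M^\om$. For large $j$, consider the curve $\{v=j,\ \mathbf x/r=\om\}$ from $\Si$ to the axis. It starts outside $J^+(\{r\le R\})$ and ends inside, so it contains a point $p_j$ of the boundary of this set.

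By Lemma \ref{angle}, the null generator which joins $\{r=R\}$ to $p_j$ lies in $F_\om$. The points $p_j$ leave every compact set. So a subsequence of these generators converges to a future complete null geodesic in $F_\om\cap\pr J^+(\{r\le R\})$. Viewed in $\M$, this geodesic lies on $C_R$.\qed

\end{document}
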